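\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,times}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\CC{\mathbb C}
\def\SU{\mathrm{SU}}
\def\UU{\mathrm{U}}
\def\tr{\mathrm{Tr}}
\def\re{\mathrm{Re}}
\def\cA{\mathcal A}
\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title{Products of Exponentially Small Sets in the Special Unitary Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how large subsets of $\SU(n)$ must be for their product to cover the group. We prove that any four sets of Haar measure at least $e^{-cn}$ suffice, which is optimal up to the constant $c$. In particular, the largest measure of a set with no solution to $xyz=w$ is $e^{-\Theta(n)}$. This settles the four-variable form of a question of Gowers. For three sets we prove that measure $e^{-cn^{2/3}}$ suffices, so every product-free set is smaller than this. The previous bound, due to Ellis, Kindler, Lifshitz and Minzer \cite{EKLM}, was $e^{-cn^{1/3}}$, and it is the limit of arguments based on product mixing. Gowers's original three-variable question remains open. The proof combines a density increment argument with a chain rule that exposes one vector at a time, in the spirit of the treatment of anisotropic Wishart matrices in \cite{EM}.
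\end{abstract}
\centerline{\emph{Keywords:} product-free sets, compact Lie groups, signed triangles, level inequalities}

\section{Introduction}
In his work on quasirandom groups, Gowers \cite{G} considered \emph{product-free} subsets of $\SU(n)$, that is, sets with no solution to $xy=z$. He showed that their Haar measure $\mu$ is $O(n^{-1/3})$, and asked whether it must be exponentially small in $n$. Here we answer the analogous question for equations in four variables, and double the best known exponent for three variables.

One cannot hope for more than an exponential bound. Consider
\begin{equation}\label{example}
A=\left\{x\in\SU(n):\ |xe_1-\mathbf{i}e_1|<\tfrac13\right\},
\end{equation}
which has measure at least $e^{-Cn}$. A product of $j$ elements of $A$ sends $e_1$ to within $j/3$ of $\mathbf{i}^je_1$. Hence $A$ contains no solution to $xy=z$ or to $xyz=w$, and $A^4\neq\SU(n)$.

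In statistical terms, the problem compares a uniformly random solution of $x_1\cdots x_q=\mathrm I$ with $q$ independent elements of the group. Let $f_i$ be the density of the uniform distribution on a set $A_i$. The probability of $A_1\times\dots\times A_q$ under the first law, divided by its probability under the second, equals
\begin{equation}\label{count}
f_1*\dots*f_q(\mathrm I)=1+\sum_{\lambda\neq \mathrm{triv}}d_\lambda\tr\left(\hat f_1(\lambda)\cdots\hat f_q(\lambda)\right).
\end{equation}
The sum runs over the irreducible representations, and $d_\lambda$ is the dimension. For $q=3$, the standard representation and its dual contribute $2n\,\re\,\tr(M_1M_2M_3)$, where $M_i$ is the barycenter of $A_i$. This is a weighted count of \emph{signed triangles}. For sets of measure $e^{-L}$ it can be of order $\sqrt{L^3/n}$, with either sign.

\subsection{Previous work}
The best bound known to us for Gowers's question is the following.
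\begin{theorem}[\cite{EKLM}]\label{thm: EKLM}
There is an absolute constant $c>0$ such that every measurable product-free set $A\subset\SU(n)$ satisfies $\mu(A)\leq e^{-cn^{1/3}}$.
\end{theorem}
It is proved by establishing \emph{product mixing}: for sets of larger measure, \eqref{count} is close to $1$. It is also shown in \cite{EKLM} that the exponent $1/3$ is sharp for mixing. The main tool there is a level inequality. The squared norm $W_k$ of the degree-$k$ part of $f_i$ is at most $(CL/k)^k$, while representations of degree $k$ have dimension at least $(cn/k)^k$. With $q$ sets, these estimates control \eqref{count} for $L\leq cn^{1-2/q}$. For $q=4$ this is the range $L\leq c\sqrt n$ used in \cite{AGL}. As far as we know, no bounded number of factors was known to suffice when $L=cn$.

A threshold of the same cubic form governs the detection of geometry in random graphs \cite{BDER}. Eldan and Mikulincer \cite{EM} studied graphs on $N$ vertices generated by Gaussian vectors whose covariance has eigenvalues $\alpha$. Signed triangles detect the geometry when $(\norm{\alpha}_2/\norm{\alpha}_3)^6\ll N^3$, and no test does when $(\norm{\alpha}_2/\norm{\alpha}_4)^4\gg N^3$. Their lower bound, which builds on \cite{BG}, adds the vectors one by one. The information gained at each step is bounded by the Hilbert--Schmidt norm of a conditional moment matrix, which is small at first and grows with the number of vectors already exposed. We use a similar scheme.

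\subsection{Main results and ideas}
\begin{theorem}\label{thm: main}
There is an absolute constant $c>0$ such that the following hold for all $n\geq2$ and all measurable $A_1,A_2,A_3,A_4\subset\SU(n)$.\\
(a) If $\mu(A_i)\geq e^{-cn}$ for $i=1,2,3,4$, then $A_1A_2A_3A_4=\SU(n)$.\\
(b) If $\mu(A_i)\geq e^{-cn^{2/3}}$ for $i=1,2,3$, then $A_1A_2A_3=\SU(n)$.
\end{theorem}
Apply the theorem to copies of $A$ and one copy of $A^{-1}$. Part (a) shows that a set with no solution to $xyz=w$ has measure less than $e^{-cn}$. By \eqref{example}, both this and part (a) are sharp up to the value of $c$. Part (b) shows that a product-free set has measure less than $e^{-cn^{2/3}}$. We do not know how to close the remaining gap. The three-set form of Gowers's question is as follows.
\begin{conjecture}
The conclusion of Theorem \ref{thm: main}(b) holds whenever $\mu(A_i)\geq e^{-cn}$.
\end{conjecture}

Since mixing fails in our range, we first pass to a subgroup. Prescribing $x_iu_i=u_{i-1}$ for unit vectors $u_1,\dots,u_q=u_0$ turns the equation $x_1\cdots x_q=\mathrm I$ into the same equation in $\SU(n-1)$. We show that a suitable sequence of such restrictions replaces the level inequality by its square root. Below, $\SU(m)$ is the upper left block of $\SU(n)$. The level weights $W_k$ are defined in Section \ref{sec: prelim}.

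\begin{theorem}\label{thm: structure}
There are absolute constants $C,\delta_0,n_0>0$ with the following property. Let $q\in\{3,4\}$ and $n\geq n_0$, and let $L$ be an integer with $\sqrt n\leq L\leq\delta_0n$. Let $A_1,\dots,A_q\subset\SU(n)$ be Borel sets with $\prod_i\mu(A_i)\geq e^{-L}$. Then there exist $m\geq n/2$, elements $g_1,\dots,g_q=g_0$ of $\SU(n)$, and Borel sets $B_i\subset\SU(m)$ such that
$$g_{i-1}B_ig_i^{-1}\subset A_i,\qquad \prod_i\mu(B_i)\geq e^{-2L},\qquad W_k(B_i)\leq\left(\frac{CL}{k}\right)^{k/2}\quad\text{for }1\leq k\leq L.$$
\end{theorem}

To prove this, we choose the restriction that maximizes the product of the densities, with a penalty of order $L/n$ for each lost dimension. We then expose the action of a random element of $B_i$ on $r$ random vectors, one at a time. The $j$th vector reveals about $W_1/n$ units of information, where $W_1$ is the squared Hilbert--Schmidt norm of the conditional barycenter, suitably scaled. For a general set $W_1$ may be of order $L$. For our sets it is only $O(\sqrt L+jL/n)$, because a larger barycenter would lead to a better restriction. Summing over $j$ bounds a $\chi^2$-divergence, and this bound controls all levels at once. The main difficulty is that neighboring sets share the vectors $u_i$, so a restriction which helps one set may destroy another.

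Several ingredients have predecessors. Density increments that lead to ``global'' sets were used for the alternating group in \cite{KLM}. Slicing one dimension at a time appears in \cite{FR} and, on the sphere, in \cite{KR}. Wang \cite{W} uses a related decomposition of Gaussian measures into fixed coordinates and sub-Gaussian components. The Gaussian coupling in Lemma \ref{lem: hyper} is a variant of the one in \cite{EKLM}.

\section{Preliminaries}\label{sec: prelim}
The letters $c,C$ denote positive absolute constants which may change from line to line. Numbered constants keep their values. Throughout, $n$ is large, $L$ is an integer, and
$$\sqrt n\leq L\leq \delta_0n,\qquad \delta:=L/n,$$
where $\delta_0$ is a small absolute constant. In this section and the next, $n/2\leq m\leq n$.

We write $\langle v,w\rangle=v^*w$, and $\sigma$ for the uniform probability measure on the unit sphere of $\CC^m$. For a unit vector $w$ and $v\sim\sigma$, we have the standard estimates
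\begin{equation}\label{caps}
\PP\left(|\re\langle v,w\rangle|\geq \tfrac{h}{\sqrt m}\right)\leq2e^{-h^2},\qquad
\PP\left(\re\langle v,w\rangle\geq \tfrac{h}{\sqrt m}\right)\geq ce^{-Ch^2},
\end{equation}
the second for $0\leq h\leq c\sqrt m$. For probability measures $\pi\ll P$ and bounded $\phi$, the relative entropy satisfies
\begin{equation}\label{entropy}
\EE_\pi\phi\leq\mathrm{Ent}[\pi||P]+\ln\EE_Pe^{\phi}.
\end{equation}

We refer to \cite{FH} for representation theory. An irreducible representation $\pi_\lambda$ of $\SU(m)$ has highest weight $\lambda=\sum_ic_i\omega_i$, where the $\omega_i$ are the fundamental weights. Its \emph{level} is $k=\sum_ic_i\min(i,m-i)$. If $k\leq m/4$, then $\pi_\lambda$ is the restriction of the representation of $\UU(m)$ with highest weight $(\lambda^+,0,\dots,0,-\lambda^-)$. Here $\lambda^+$ and $\lambda^-$ are partitions of integers $a$ and $b$ with $a+b=k$, and $\lambda^-$ is listed in reverse order. This representation occurs in $(\CC^m)^{\otimes a}\otimes(\overline{\CC^m})^{\otimes b}$, and we say that it has type $(a,b)$. Let $D_r(\lambda)$ be the dimension of the space of $\SU(m-r)$-fixed vectors. By the branching rule, $D_1(\lambda)\leq1$.

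\begin{lemma}\label{lem: dim}
Let $\lambda$ have level $k\geq1$.\\
(a) If $k\leq m/4$, then $d_\lambda\geq(m/3k)^k$.\\
(b) If $4k\leq r\leq m-2$, then $D_r(\lambda)/d_\lambda\geq(r/4m)^k$.\\
(c) If $k>L$, then $d_\lambda\geq e^{100L}$.
\end{lemma}
\begin{proof}
For $j\geq4k$, let $d^{(j)}$ be the dimension of the representation of $\UU(j)$ with highest weight $(\lambda^+,0,\dots,0,-\lambda^-)$. By Weyl's formula, $d^{(j)}$ is the product of the dimensions attached to $\lambda^+$ and to $\lambda^-$ separately, multiplied by
$$\prod_{i,l}\frac{1+(\lambda^+_i+\lambda^-_l)/N_{il}}{(1+\lambda_i^+/N_{il})(1+\lambda_l^-/N_{il})},\qquad N_{il}=j+1-i-l\geq3k.$$
Each factor lies between $(1+\lambda_i^+\lambda_l^-/N_{il}^2)^{-1}$ and $1$, so this product lies in $[\frac12,1]$. The hook-content formula now gives
$$\tfrac12(3j/4)^k\leq h_\lambda\, d^{(j)}\leq(5j/4)^k,$$
where $h_\lambda\leq k^k$ is the product of the hook lengths of $\lambda^+$ and $\lambda^-$. This proves (a).

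For (b), take an extremal weight vector whose weight is $(\lambda^+,0,\dots,0,-\lambda^-)$ on the last $r$ coordinates and zero elsewhere. It is fixed by $\SU(m-r)$, and it is a highest weight vector for the commuting copy of $\UU(r)$. Hence $D_r(\lambda)\geq d^{(r)}$, and (b) follows.

For (c), Weyl's formula shows that removing a fundamental weight from $\lambda$ does not increase $d_\lambda$. If $\lambda$ contains some $\omega_i$ with $\min(i,m-i)>L$, then $d_\lambda\geq\binom mL$. Otherwise, remove fundamental weights until the level lies in $(L,2L]$, and apply (a). In both cases $d_\lambda\geq(m/6L)^L\geq e^{100L}$, since $\delta_0$ is small.
\end{proof}

A function on $\SU(m)$ \emph{has level $k$} if it is a linear combination of matrix coefficients of representations of level $k$. We use the same term for a function on the sphere if its lift $g\mapsto P(ge_m)$ has level $k$.

\begin{lemma}\label{lem: hyper}
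If $P$ has level $k\leq L$ and $p\geq2$, then $\norm{P}_p\leq(C\sqrt p)^k\norm{P}_2$. The same holds for functions with values in a Hilbert space.
\end{lemma}
\begin{proof}
The Hilbert-valued case follows from the scalar case by Minkowski's inequality. There are $k+1$ types, so we may assume that $P=\sum_\lambda\tr(B_\lambda\pi_\lambda)$ involves a single type $(a,b)$. Then $P$ extends to $\UU(m)$, and $|P|$ has the same distribution on both groups.

Let $\Gamma$ be an $m\times m$ matrix of independent standard complex Gaussians, with polar decomposition $\Gamma=xR$. The matrix $x$ is Haar distributed and independent of $R$, and the law of $R$ is invariant under conjugation. Realize each $\pi_\lambda$ on a subspace of the tensor space, and let $R_\lambda$ be the compression of $R^{\otimes a}\otimes\bar R^{\otimes b}$ to this subspace. By Schur's lemma, $\EE R_\lambda=\gamma_\lambda\mathrm I$ for a scalar $\gamma_\lambda$, and $\EE\ln R$ is also scalar. Jensen's inequality gives
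$$\gamma_\lambda\geq\exp\left(\frac km\EE\ln\det R\right)\geq(cm)^{k/2}.$$
Here we used that $\det R^2$ is distributed as a product of independent Gamma variables with parameters $1,\dots,m$.

The function $Q=\sum_\lambda\gamma_\lambda^{-1}\tr(B_\lambda\pi_\lambda(x)R_\lambda)$ is a polynomial of degree $k$ in $\Gamma$ and $\bar\Gamma$, and $\EE[Q|x]=P(x)$. By Schur orthogonality,
$$\norm{Q}_2^2\leq(cm)^{-k}\,\EE\norm{\Gamma}_{op}^{2k}\,\norm{P}_2^2\leq C^k\norm{P}_2^2.$$
Gaussian hypercontractivity \cite[Chapter 5]{J} yields $\norm{P}_p\leq\norm{Q}_p\leq p^{k/2}\norm{Q}_2$.
\end{proof}

For a probability density $f$ on $\SU(m)$, put $\hat f(\lambda)=\int f\pi_\lambda\,d\mu$ and $w_\lambda=d_\lambda\lVert\hat f(\lambda)\rVert_{HS}^2$. Let $f^{(k)}$ be the level-$k$ part of $f$, and define
$$W_k(f)=\lVert f^{(k)}\rVert_2^2=\sum_{\lambda\text{ of level }k}w_\lambda.$$
Notation defined for densities is applied to a set $A$ through $f=\mathbf 1_A/\mu(A)$. We call $f$ \emph{admissible} if $f\leq e^{9L}$. In that case, H\"older's inequality with $p=2L/k$ gives $W_k=\langle f,f^{(k)}\rangle\leq e^{9L/p}\lVert f^{(k)}\rVert_p$. Lemma \ref{lem: hyper} then yields the usual level inequality,
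\begin{equation}\label{level}
W_k(f)\leq(C_0L/k)^k,\qquad1\leq k\leq L.
\end{equation}

\section{Estimates for random slices}
\subsection{Exposing one vector}
For each unit vector $u\in\CC^m$ choose $g_u\in\SU(m)$ with $g_ue_m=u$, in a Borel way. The \emph{slice} of $A\subset\SU(m)$ on which $xu=v$ is
$$A[v,u]=\{y\in\SU(m-1):\ g_vyg_u^{-1}\in A\}.$$
For a density $f$, define
$$\kappa_f(v,u)=\int_{\SU(m-1)}f(g_vyg_u^{-1})\,dy,$$
so that $\kappa_A(v,u)=\mu(A[v,u])/\mu(A)$. This kernel is doubly stochastic: it integrates to $1$ in either variable, for every value of the other. Set
$$\rho_f(w)=\max\left\{\norm{\kappa_f(w,\cdot)-1}_2,\ \norm{\kappa_f(\cdot,w)-1}_2\right\}.$$
Applying the same averaging to the levels of $f$ gives an orthogonal decomposition
$$\kappa_f=1+\sum_{k=1}^L\kappa^{(k)}+\kappa^{>},$$
where $\kappa^{(k)}$ has level $k$ in each variable. By Schur orthogonality, $\lambda$ contributes $w_\lambda D_1(\lambda)/d_\lambda$ to $\norm{\kappa_f}_2^2$. Hence, for admissible $f$, Lemma \ref{lem: dim} gives
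\begin{equation}\label{kernel}
\lVert\kappa^{(k)}\rVert_2^2\leq(3k/m)^kW_k(f),\qquad\norm{\kappa^>}_2\leq e^{-45L}.
\end{equation}
If $M=\int xf(x)\,d\mu(x)$ is the barycenter, then
\begin{equation}\label{barycenter}
W_1(f)=2m\norm{M}_{HS}^2,\qquad\kappa^{(1)}(v,u)=2m\,\re\langle v,Mu\rangle,\qquad\lVert\kappa^{(1)}\rVert_2^2=W_1(f)/m.
\end{equation}

\begin{lemma}\label{lem: L3}
If $f$ is admissible, then $\norm{\kappa_f-1}_3\leq C\sqrt\delta$. Consequently, $\norm{\rho_f}_3\leq C\sqrt\delta$ and $\EE\kappa_f^3\leq1+C\delta$.
\end{lemma}
\begin{proof}
By \eqref{level}, \eqref{kernel} and Lemma \ref{lem: hyper} in each variable, $\lVert\kappa^{(k)}\rVert_4\leq(C\delta)^{k/2}$. These bounds sum to at most $C\sqrt\delta$. Since $\kappa_f\leq e^{9L}$, it follows that $\norm{\kappa^>}_4\leq2e^{9L}$. Therefore $\norm{\kappa^>}_3\leq\norm{\kappa^>}_2^{1/3}\norm{\kappa^>}_4^{2/3}\leq e^{-L}\leq\sqrt\delta$. The last two assertions follow from Jensen's inequality and from $\EE\kappa_f=1$, respectively.
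\end{proof}

Better level bounds allow us to use much rarer vectors. In the next lemma, and in the rest of the paper, the constants $c,C$ do not depend on $K$.

\begin{lemma}\label{lem: tails}
Let $K\geq1$ and $0\leq S\leq2L$. Suppose that $f$ is admissible and
\begin{equation}\label{improved}
W_k(f)\leq\left(\frac{K(S+\sqrt{Lk})}{k}\right)^k,\qquad1\leq k\leq L.
\end{equation}
Let $1\leq t\leq10L$, and assume that $\tau:=K(t(S+\sqrt L)+L)/n$ is smaller than a suitable absolute constant. Then:\\
(a) $\sigma(\rho_f>C\sqrt\tau)\leq e^{-t}/4$.\\
(b) For all $u$ in a set of measure at least $0.99$,
$$\sigma\left(v:\ |\kappa_f(v,u)-1-\kappa^{(1)}(v,u)|>C\tau\right)\leq e^{-t}.$$
\end{lemma}
\begin{proof}
Let $P$ be a level-$k$ function, possibly Hilbert-valued, and take $p=3+t/k$. By Lemma \ref{lem: hyper} and Markov's inequality, $|P|\leq(C\sqrt p)^k\norm{P}_2$ outside a set of measure $e^{-kp}=e^{-t-3k}$. Since $p(S+\sqrt{Lk})\leq t(S+\sqrt L)+9L$, the bounds \eqref{kernel} and \eqref{improved} give
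$$(C\sqrt p)^k\lVert\kappa^{(k)}\rVert_2\leq(C'\tau)^{k/2}.$$
For (a), apply this to the $L^2$-valued functions $w\mapsto\kappa^{(k)}(w,\cdot)$ and $w\mapsto\kappa^{(k)}(\cdot,w)$, and sum over $k\geq1$. By Markov's inequality, $\kappa^>$ contributes at most $e^{-10L}\leq\tau$ outside a set of measure $2e^{-70L}$.

For (b), Markov's inequality shows that, with probability at least $0.99$ over $u$, we have $\norm{\kappa^>(\cdot,u)}_2\leq20e^{-45L}$ and $\lVert\kappa^{(k)}(\cdot,u)\rVert_2\leq20^k\lVert\kappa^{(k)}\rVert_2$ for all $k\leq L$. For such $u$, repeat the argument with the functions $\kappa^{(k)}(\cdot,u)$, summing over $k\geq2$.
\end{proof}

\subsection{Exposing several vectors}
Let $A\subset\SU(m)$ have density $f$, and let $m-r\geq n/2$. For independent Haar elements $g,g'\in\SU(m)$, put
$$F_r(g,g')=\int_{\SU(m-r)}f(gyg'^{-1})\,dy,\qquad Z_r(A)=\EE F_r^2.$$
Thus $Z_r(A)-1$ is a $\chi^2$-divergence, which measures how much the action on $r$ random vectors reveals about $A$. We have $1\leq Z_r(A)\leq1/\mu(A)$ and $Z_0(A)=1$. Schur orthogonality gives $Z_r(A)=\sum_\lambda w_\lambda D_r(\lambda)/d_\lambda$. So, by Lemma \ref{lem: dim},
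\begin{equation}\label{ZtoW}
W_k(A)\leq(4m/r)^kZ_r(A)\qquad\text{whenever }4k\leq r.
\end{equation}
Conditioning on $v=ge_m$ and $u=g'e_m$ gives the chain rule
\begin{equation}\label{chain}
Z_r(A)=\EE_{u,v}\left[\kappa_A(v,u)^2Z_{r-1}(A[v,u])\right],
\end{equation}
where empty slices, and slices of measure zero, contribute zero.

\begin{lemma}\label{lem: crude}
If $\mu(A)\geq e^{-8L}$, then $Z_r(A)\leq\EE F_r^3\leq e^{C_1\delta r}$.
\end{lemma}
\begin{proof}
The first inequality holds because $\EE F_r=1$. For the second, we may assume $r\geq1$. Let $\phi=\max(\mathbf 1_A,e^{-9L})$. Every iterated slice of $\phi$ takes values in $[e^{-9L},1]$, so it is admissible after normalization. By Lemma \ref{lem: L3}, each slicing step multiplies the expected cube of the integral by at most $1+C\delta$. Since $\mathbf 1_A\leq\phi$ and $\int\phi\leq(1+e^{-L})\mu(A)$, we obtain $\EE F_r^3\leq(1+e^{-L})^3(1+C\delta)^r$.
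\end{proof}

The next lemma shows that a small set of vectors contributes little to \eqref{chain}.

\begin{lemma}\label{lem: exceptional}
Let $\mu(A)\geq e^{-8L}$, $r\geq1$ and $t\geq1$. Let $E$ be a Borel subset of the sphere with $\sigma(E)\leq e^{-2t}$. Then the pairs with $u\in E$ or $v\in E$ contribute at most a fraction $C(\delta+e^{-t})/t$ of the expectation in \eqref{chain}.
\end{lemma}
\begin{proof}
Let $\pi$ be the law of $(g,g')$ with density $F_r^2/Z_r(A)$. The fraction in question is $\pi(u\in E\text{ or }v\in E)$, and by symmetry it suffices to treat $u$. By Jensen's inequality and Lemma \ref{lem: crude},
$$\mathrm{Ent}[\pi||\mu\otimes\mu]\leq2\EE_\pi\ln F_r\leq2\ln\EE F_r^3\leq2C_1\delta r.$$
Let $U$ be the span of the last $r$ columns of $g'$, and let $\phi(U)$ be the proportion of the unit sphere of $U$ that lies in $E$. The function $F_r$ is invariant under $(g,g')\mapsto(gh,g'h)$ for $h\in\mathrm S(\UU(m-r)\times\UU(r))$. Hence, under $\pi$ and given $U$, the vector $u$ is uniform on the unit sphere of $U$. It follows that $\pi(u\in E)=\EE_\pi\phi(U)$.

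Under Haar measure, $U$ is distributed as the span of independent vectors $\xi_1,\dots,\xi_r\sim\sigma$. Given $U$, each $\xi_j$ is uniform on its unit sphere. By Jensen's inequality,
$$\EE e^{tr\phi(U)}\leq\EE e^{t\#\{j:\,\xi_j\in E\}}\leq(1+e^{-t})^r.$$
Now \eqref{entropy} gives $tr\,\EE_\pi\phi(U)\leq2C_1\delta r+re^{-t}$.
\end{proof}

\section{Proof of Theorem \ref{thm: structure}}
A \emph{configuration} is a $q$-tuple $\cA$ of Borel sets of positive measure in some $\SU(m)$, obtained from the original sets by finitely many operations of the following two kinds.
\begin{itemize}
\item Replace one of the sets by a subset.
\item Choose unit vectors $u_1,\dots,u_q=u_0$, and replace each $A_i$ by $A_i[u_{i-1},u_i]$.
\end{itemize}
Every configuration satisfies the inclusions in Theorem \ref{thm: structure} for suitable $g_i$. The \emph{cost} of a configuration $\cA=(A_1,\dots,A_q)$ of dimension $m$ is
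$$\sum_{i=1}^q\ln\frac1{\mu(A_i)}+20\delta(n-m).$$
The infimum of the cost over all configurations lies in $[0,L]$. The \emph{slack} $S(\cA)\geq0$ is the cost of $\cA$ minus this infimum. A configuration with slack $S$ has $\prod_i\mu(A_i)\geq e^{-L-S}$. If $S\leq2L$, its dimension is at least $0.85n$.

Write $\rho_\cA=\max_i\rho_{A_i}$. We first record when a slice of one set extends to all of them.

\begin{lemma}\label{lem: complete}
Let $A$ be a member of $\cA$. Suppose that $\kappa_A(v,u)>0$ and $\rho_\cA(u),\rho_\cA(v)\leq\frac12$. Then $A[v,u]$ is a member of a configuration $\cA'$ with
$$S(\cA')\leq S(\cA)+20\delta+2\rho_\cA(u)\rho_\cA(v)-\ln\kappa_A(v,u).$$
\end{lemma}
\begin{proof}
By cyclic symmetry we may take $A=A_1$. Put $u_0=u_q=v$ and $u_1=u$. Doubly stochastic kernels fix the constants and are contractions on $L^2$. Hence, by the Cauchy--Schwarz inequality,
$$\EE_{u_2,\dots,u_{q-1}}\prod_{i=2}^q\kappa_{A_i}(u_{i-1},u_i)\geq1-\norm{\kappa_{A_2}(u,\cdot)-1}_2\norm{\kappa_{A_q}(\cdot,v)-1}_2\geq e^{-2\rho_\cA(u)\rho_\cA(v)}.$$
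Choose $u_2,\dots,u_{q-1}$ for which the product is at least its average.
\end{proof}

We will prove the following statement for all $m$, with an absolute constant $K$.
\begin{quote}
$(\mathrm W_m)$\quad Every member of every configuration of dimension $m$ and slack $S\leq2L$ satisfies \eqref{improved}.
\end{quote}
Theorem \ref{thm: structure} follows by choosing a configuration with $S\leq1$. The constant $K$ is fixed in Section \ref{sec: induction}, and $\delta_0$ is then chosen small in terms of $K$.

\subsection{A bound on the barycenter}
The first task is to improve \eqref{improved} at level one, to a bound whose constant does not involve $K$.

\begin{lemma}\label{lem: level one}
Assume $(\mathrm W_{m'})$ for all $m'\leq m$. If $A$ is a member of a configuration of dimension $m$ and slack $S\leq L$, then
$$W_1(A)\leq C_2(S+\sqrt L),$$
where $C_2$ does not depend on $K$.
\end{lemma}
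\begin{proof}
Let $M$ be the barycenter of $A$. Put $b=\norm{M}_{HS}$ and $W=W_1(A)=2mb^2$. We may assume $W\geq S+\sqrt L$, and by \eqref{level} we have $W\leq C_0L$. We will lower the slack by $cW$.

\subsubsection*{Step 1 -- A linear constraint.}
The function $\re\,\tr(M^*x)$ has mean $b^2$ on $A$, and it is at most $b\sqrt m$. So it is at least $b^2/2$ on a subset of $A$ of relative measure at least $b/(2\sqrt m)\geq1/(3n)$. Replace $A$ by this subset. The slack grows by at most $\ln(3n)\leq\sqrt L$.

\subsubsection*{Step 2 -- One profitable slice.}
Consider a configuration $\cA'$ of dimension $m'\leq m$ and slack $S'\leq S+\sqrt L$. Suppose that it has a member $A'$ for which
\begin{equation}\label{constraint}
\re\,\tr(N^*x)\geq\beta\quad\text{for all }x\in A',\qquad\text{where }\norm{N}_{HS}\leq b\text{ and }\beta\geq b^2/4.
\end{equation}
We claim that one slicing operation lowers the slack by at least $\sqrt\delta/2$, and preserves the linear constraint with $\beta$ replaced by $\beta-C\sqrt\delta/n$ and with a new matrix of norm at most $b$.

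Set $t=C_3\delta/b^2$, where $C_3$ is a large absolute constant. Since $\delta/b^2=2m\delta/W$ lies between $1/C_0$ and $2\sqrt L$, we have $5\leq t\leq10L$. Also $S'+\sqrt L\leq2W$, so $t(S'+\sqrt L)\leq4C_3L$. Lemma \ref{lem: tails} therefore applies to all members of $\cA'$, with $\tau\leq CK\delta$.

By \eqref{constraint}, the barycenter $M'$ of $A'$ satisfies $\norm{M'}_{HS}\geq b/4$. For $u\sim\sigma$ we have $\EE|M'u|^2=\norm{M'}_{HS}^2/m'$ and $\EE|M'u|^4\leq2(\EE|M'u|^2)^2$. By the Paley--Zygmund inequality, $|M'u|\geq b/(6\sqrt{m'})$ with probability at least $1/8$. Hence we can fix a vector $u$ for which the conclusion of Lemma \ref{lem: tails}(b) holds for $A'$, and
$$|M'u|\geq\frac b{6\sqrt{m'}},\qquad|Nu|\leq\frac{10b}{\sqrt{m'}},\qquad\rho_{\cA'}(u)\leq C\sqrt{K\delta}.$$

Now take $v\sim\sigma$. By \eqref{barycenter}, and by \eqref{caps} with $h=3\sqrt\delta/b$, the event $\kappa^{(1)}(v,u)\geq\sqrt\delta$ has probability at least $ce^{-C\delta/b^2}$. This exceeds $10e^{-t}$ when $C_3$ is large. On the other hand, by Lemma \ref{lem: tails} and \eqref{caps}, each of the following fails with probability at most $2e^{-t}$:
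\begin{gather*}
|\kappa_{A'}(v,u)-1-\kappa^{(1)}(v,u)|\leq CK\delta,\qquad\rho_{\cA'}(v)\leq C\sqrt{K\delta},\\
|\re\langle v,Nu\rangle|\leq\sqrt{t/m'}\,|Nu|\leq C\sqrt\delta/n.
\end{gather*}
Fix a vector $v$ for which all four events occur. By Lemma \ref{lem: complete}, $A'[v,u]$ belongs to a configuration with slack at most
$$S'+CK\delta-\ln\left(1+\sqrt\delta-CK\delta\right)\leq S'-\sqrt\delta/2.$$
Finally, let $N'$ be the upper left $(m'-1)\times(m'-1)$ block of $g_v^{-1}Ng_u$. Then $\norm{N'}_{HS}\leq b$, and for $x=g_vyg_u^{-1}$,
$$\re\,\tr(N^*x)=\re\,\tr(N'^*y)+\re\langle v,Nu\rangle.$$
This proves the claim.

\subsubsection*{Final step -- Iteration.}
We start with $\beta=b^2/2$, so Step 2 can be repeated at least $\lfloor cb^2n/\sqrt\delta\rfloor\geq c'W/\sqrt\delta$ times. The slack never exceeds $S+\sqrt L\leq2L$, so the dimension stays above $0.85n$ throughout. The final slack is at most $S+\sqrt L-c'W/2$, and it is nonnegative. The lemma follows.
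\end{proof}

\subsection{Summing along the chain rule}\label{sec: induction}
Let $\Lambda=\max(C_1,2C_2+5)$. For an absolute constant $D$, chosen in the proof of Claim \ref{claim: step}, define
$$H(S,r)=\frac{\Lambda r}n\left(S+\sqrt L+D\delta r\right).$$
We prove $(\mathrm W_m)$ together with the following statement.
\begin{quote}
$(\mathrm Z_m)$\quad Every member $A$ of every configuration of dimension $m$ and slack $S\leq L$ satisfies $Z_r(A)\leq e^{H(S,r)}$ for all $0\leq r\leq n/(4\Lambda)$.
\end{quote}
The proof is by induction on $m$. Both statements are vacuous for $m<0.85n$. Assume that they hold in all dimensions smaller than $m$.

Fix a configuration $\cA$ of dimension $m$ and slack $S\leq L$, a member $A$, and $1\leq r\leq n/(4\Lambda)$. Write
$$s=S+\sqrt L\leq2L,\qquad\kappa=\kappa_A,\qquad\rho=\rho_\cA,\qquad V=\norm{\kappa-1}_2^2.$$
Call a pair $(u,v)$ \emph{good} if $\rho(u),\rho(v)\leq\frac12$. Let $\varepsilon$ be the fraction of the expectation in \eqref{chain} that comes from the remaining pairs.

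\begin{claim}\label{claim: step}
We have
$$(1-\varepsilon)Z_r(A)\leq\exp\left(H(S,r)-\frac{\Lambda s}n+V+e^{-3L}\right).$$
\end{claim}
\begin{proof}
Consider a good pair with $\kappa=\kappa(v,u)>0$. Let $S'$ be the slack of the configuration given by Lemma \ref{lem: complete}, so that
\begin{equation}\label{new slack}
S'\leq S+20\delta+2\rho(u)\rho(v)-\ln\kappa.
\end{equation}
If $S'\leq7L$, then $Z_{r-1}(A[v,u])\leq e^{H(S',r-1)}$. This is $(\mathrm Z_{m-1})$ when $S'\leq L$, and it follows from Lemma \ref{lem: crude} and $\Lambda\geq C_1$ when $L<S'\leq7L$. If $S'>7L$, then \eqref{new slack} forces $\kappa\leq e^{-5L}$, and so
$$\kappa^2Z_{r-1}(A[v,u])\leq\frac{\kappa^2}{\mu(A[v,u])}=\frac\kappa{\mu(A)}\leq e^{-3L}.$$
Put $\theta=\Lambda(r-1)/n\in[0,\frac14]$. Substituting these bounds and \eqref{new slack} into \eqref{chain} gives
$$(1-\varepsilon)Z_r(A)\leq e^{H(S,r-1)+20\theta\delta}\,\EE\left[\kappa^{2-\theta}\left(1+4\theta\rho(u)\rho(v)\right)\right]+e^{-3L}.$$
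By Jensen's inequality, $\EE\kappa^{2-\theta}\leq(1+V)^{1-\theta/2}\leq1+V$. By H\"older's inequality, the independence of $u$ and $v$, and Lemma \ref{lem: L3},
$$\EE\left[\kappa^{2-\theta}\rho(u)\rho(v)\right]\leq\lVert\kappa^{2-\theta}\rVert_{3/2}\norm{\rho}_3^2\leq C\delta.$$
So, for an absolute constant $D$, which we now fix,
$$(1-\varepsilon)Z_r(A)\leq\exp\left(H(S,r-1)+D\theta\delta+V+e^{-3L}\right).$$
It remains to note that $H(S,r)-H(S,r-1)\geq\Lambda s/n+D\theta\delta$.
\end{proof}

We use the claim twice. Crude estimates of $\varepsilon$ and $V$ give $(\mathrm W_m)$, which in turn gives estimates that are precise enough for $(\mathrm Z_m)$.

\subsubsection*{Step 1 -- Proof of $(\mathrm W_m)$.}
By Lemma \ref{lem: L3}, $V\leq C\delta$ and $\sigma(\rho>\frac12)\leq C\delta^{3/2}$. Since $\delta$ is small, Lemma \ref{lem: exceptional} gives $\varepsilon\leq\frac12$. Hence Claim \ref{claim: step} yields
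$$Z_r(A)\leq3e^{H(S,r)}\qquad\text{for all }1\leq r\leq n/(4\Lambda).$$
Given $1\leq k\leq L$, choose
$$r=\left\lfloor\frac{nk}{4\Lambda(S+\sqrt{Lk})}\right\rfloor.$$
We have $k\leq S+\sqrt{Lk}\leq2L$, so $4k\leq r\leq n/(4\Lambda)$ when $\delta_0$ is small. Moreover,
$$H(S,r)\leq k+\Lambda DL(r/n)^2\leq(1+D)k.$$
By \eqref{ZtoW},
$$W_k(A)\leq3e^{(1+D)k}\left(\frac{32\Lambda(S+\sqrt{Lk})}k\right)^k.$$
This is \eqref{improved} with
$$K=\max\left(C_0,\ 96\Lambda e^{1+D}\right),$$
which is an absolute constant. For configurations with $L<S\leq2L$, the bound \eqref{improved} follows directly from \eqref{level}. Thus $(\mathrm W_m)$ holds.

\subsubsection*{Step 2 -- The variance is of order $s/n$.}
Lemma \ref{lem: level one} is now available. Together with \eqref{barycenter}, it gives $\lVert\kappa^{(1)}\rVert_2^2\leq2C_2s/n$. For the higher levels, we use \eqref{kernel}, $(\mathrm W_m)$, and the inequality $S+\sqrt{Lk}\leq\min(s\sqrt k,2L)$:
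$$\sum_{k=2}^L\lVert\kappa^{(k)}\rVert_2^2\leq\sum_{k\geq2}k\left(\frac{6Ks}n\right)^2(12K\delta)^{k-2}\leq CK^2\delta\,\frac sn.$$
Since $\delta_0$ is small in terms of $K$, we conclude that $V+e^{-3L}\leq(2C_2+2)s/n$.

\subsubsection*{Step 3 -- The remaining pairs contribute at most $s/n$.}
Let $t=\min\left(L,\frac{cn}{Ks}\right)$, where $c$ is a small absolute constant. Then $t\geq1$, because $s\leq2L$. Apply Lemma \ref{lem: tails}(a) to each member of $\cA$, with $2t$ in place of $t$. Here $\tau\leq2c+K\delta$, so $\sigma(\rho>\frac12)\leq e^{-2t}$. Lemma \ref{lem: exceptional} gives
$$\varepsilon\leq\frac Ct\left(\delta+\frac1t\right).$$
If $t=L$, this is at most $C/n$. Otherwise it is at most $CK^2\delta s/n$. In both cases $\varepsilon\leq s/n$, and so $-\ln(1-\varepsilon)\leq2s/n$.

\subsubsection*{Final step -- Proof of $(\mathrm Z_m)$.}
Inserting Steps 2 and 3 into Claim \ref{claim: step} gives
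$$\ln Z_r(A)\leq H(S,r)+(2C_2+4-\Lambda)\frac sn\leq H(S,r).$$
This completes the induction, and with it the proof of Theorem \ref{thm: structure}.\qed

\section{Proof of the covering theorem}
We now deduce Theorem \ref{thm: main}. Any two sets of measure greater than $\frac12$ have product $\SU(n)$. So, by decreasing $c$, we may assume that $n$ is large. We may also assume that the sets are Borel. It suffices to show that $\mathrm I\in A_1\cdots A_q$, since we can replace $A_q$ by any right translate.

Let $\delta_1>0$ be a small absolute constant, and set
$$L=\lceil\delta_1n\rceil\ \text{ if }q=4,\qquad L=\lceil\delta_1n^{2/3}\rceil\ \text{ if }q=3.$$
If $c\leq\delta_1/4$, then $\prod_i\mu(A_i)\geq e^{-L}$. Let $B_1,\dots,B_q\subset\SU(m)$ be the sets given by Theorem \ref{thm: structure}, and let $f_1,\dots,f_q$ be their densities. If $y_i\in B_i$ and $y_1\cdots y_q=\mathrm I$, then the elements $g_{i-1}y_ig_i^{-1}\in A_i$ also have product $\mathrm I$. It is therefore enough to prove that $f_1*\dots*f_q(\mathrm I)>0$.

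The densities are bounded, so their convolution is continuous and the series \eqref{count} converges absolutely to it. The term indexed by $\lambda$ has absolute value at most
$$d_\lambda\prod_{i=1}^q\lVert\hat f_i(\lambda)\rVert_{HS}=d_\lambda^{1-q/2}\prod_{i=1}^q\sqrt{w_\lambda(f_i)}.$$
By Lemma \ref{lem: dim}(c) and the Cauchy--Schwarz inequality, the levels above $L$ contribute at most $e^{-50L}\prod_i\norm{f_i}_2\leq e^{-49L}$. By Lemma \ref{lem: dim}(a) and Theorem \ref{thm: structure}, a level $1\leq k\leq L$ contributes at most
$$\left(\frac{3k}m\right)^{k(q/2-1)}\left(\frac{CL}k\right)^{kq/4}\leq
\begin{cases}
(C'L/n)^k,&q=4,\\[2pt]
(C'L^{3/4}/\sqrt n)^k,&q=3.
\end{cases}$$
For $\delta_1$ small enough, both expressions are at most $10^{-k}$. Hence
$$f_1*\dots*f_q(\mathrm I)\geq1-\frac19-e^{-49L}>0,$$
which proves both parts of Theorem \ref{thm: main}.\qed

\end{document}
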